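\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{lemma}[Thm]{Lemma}

\def\proof{{\it Proof: }}
\def\qed{\nobreak\hfill $\square$}
\def\<{\langle}
\def\>{\rangle}
\def\iH{{\cal H}}
\def\iK{{\cal K}}
\def\iL{{\cal L}}
\def\iR{{\cal R}}
\def\iV{{\cal V}}
\def\bbbc{{\mathbb C}}
\def\im{\mathrm{i}}
\def\eps{\varepsilon}
\def\Det{\mathrm{Det}\,}
\def\Tr{\mathrm{Tr}\,}

\begin{document}
\ \vskip 1cm
\centerline{\large {\bf Schmidt coefficients, the spectral gap}}
\bigskip
\centerline{\large {\bf and optimal matrix product approximation}}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine how slowly the Schmidt coefficients of the ground state of a
gapped spin chain can decay. If the gap is $\Delta$, then the $r$th coefficient
is at most $\exp(-c\sqrt{\Delta}\,\log^{3/2}r)$, and this is optimal up to the
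constant $c$ when $\log r\ge 1/\Delta$. As a consequence, the exponent $3/4$ in
the bond dimension bound of Arad, Kitaev, Landau and Vazirani is replaced by
the optimal exponent $2/3$. We also show that the ground state of $n$ spins can
be computed to accuracy $\eps$ with $2^{O(1/\Delta)}(n/\eps)^{O(1)}$ arithmetic
operations. The decay estimate comes from two determinant inequalities.
\end{abstract}

\bigskip

\section{Introduction}

Matrix product states have been the main numerical tool for quantum spin chains
since White introduced the density matrix renormalization group \cite{White}.
Their success for chains with a spectral gap was explained by the area law of
Hastings \cite{Ha}, which was made much stronger in \cite{AKLV}.

Cut a chain into two parts and let $D$ be the reduced density matrix of the
ground state on the left part. A matrix product approximation keeps the first
$\chi$ of the eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ of $D$. Its cost is
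polynomial in $\chi$, while its error is governed by the discarded weight
$$
\sum_{r>\chi}\lambda_r .
$$
The basic question is therefore what rate of decay of $\lambda_r$ is forced by
a gap $\Delta$.

In integrable models one finds $\lambda_r\approx\exp(-c\log^2r)$, and this form
was proposed as a universal one in \cite{OHA}. The estimates known for general
chains \cite{AKLV,Hu1} have essentially $\log^{4/3}r$ in place of $\log^2r$. We
show that the answer lies in between:
$$
\lambda_r\le\exp\big(-c\sqrt{\Delta}\,\log^{3/2}r\big).
$$
This is Theorem \ref{T:main}, and Theorem \ref{T:ex} shows that it is sharp.
The consequences for entropy and bond dimension are Theorems \ref{T:cor} and
\ref{T:low}. In Theorem \ref{T:alg} a corresponding bound is obtained for the
cost of finding the ground state.

\section{From Schmidt coefficients to bond dimension and volume}

A vector $\phi$ in a tensor product $\iH_A\otimes\iH_B$ of finite dimensional
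Hilbert spaces can be viewed as a matrix. Its singular values
$s_1(\phi)\ge s_2(\phi)\ge\dots$, continued by zeros, are the {\bf Schmidt
coefficients}. We use the familiar inequalities
\begin{equation}\label{E:sv}
s_r((X\otimes Y)\phi)\le\|X\|\,\|Y\|\,s_r(\phi),\qquad
|s_r(\phi)-s_r(\phi')|\le\|\phi-\phi'\|,
\end{equation}
\begin{equation}\label{E:dual}
|\<\phi,\phi'\>|\le s_1(\phi)\sum_r s_r(\phi').
\end{equation}
For a unit vector the reduced density matrix has eigenvalues
$\lambda_r=s_r(\phi)^2$, and the R\'enyi entropies are
$$
S_\alpha=\frac{1}{1-\alpha}\log\sum_r\lambda_r^\alpha\qquad(0<\alpha<1).
$$
They decrease in $\alpha$, and the limit $S_1$ is the von Neumann entropy.

The Hilbert space of a chain of $n\ge2$ sites is $(\bbbc^d)^{\otimes n}$, where
$d\ge2$. The cut $x$ separates the sites $1,\dots,x$ from the others. A vector
has {\bf bond dimension} at most $\chi$ if it has at most $\chi$ nonzero
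Schmidt coefficients at every cut. Equivalently, it is a matrix product state
built from matrices of size at most $\chi$. Operators are regarded as vectors
in $M_d^{\otimes n}$ with the Hilbert-Schmidt norm $\|\cdot\|_2$, so they have
a bond dimension as well. Bond dimensions at most add under sums and at most
multiply under products.

Let $\iR_\chi\phi$ be obtained from $\phi$ by visiting the cuts $1,\dots,n-1$
in turn and keeping the $\chi$ largest terms of the current Schmidt
decomposition. This vector has bond dimension at most $\chi$, and
\begin{equation}\label{E:round}
\|\phi-\iR_\chi\phi\|^2\le\sum_{\rm cuts}\ \sum_{r>\chi}s_r(\phi)^2
\le n\,\|\phi-\phi'\|^2
\end{equation}
for every $\phi'$ of bond dimension at most $\chi$, see \cite{Os} and also
\cite{VC}. In matrix product form, sums, products, inner products and
$\iR_\chi$ are computed at a cost polynomial in $n$, $d$ and the bond
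dimensions \cite{Os}.

Instead of a single Schmidt coefficient we shall estimate the {\bf volume}
\begin{equation}\label{E:vol}
V_r(\phi):=s_1(\phi)\cdots s_r(\phi)
=\max\Big|\Det\big[\<a_i\otimes b_j,\phi\>\big]_{i,j=1}^r\Big| .
\end{equation}
The maximum is over orthonormal systems $(a_i)$ in $\iH_A$ and $(b_j)$ in
$\iH_B$, and it is attained at the Schmidt vectors. (If $r$ exceeds one of the
dimensions, then $V_r=0$ and there is nothing to estimate.) Clearly
$s_r\le V_r^{1/r}$.

Our treatment of volumes resembles the proof of the dynamical uncertainty
principle by Gibilisco, Hiai and Petz \cite{GHP}. They compare a static volume,
the determinant of a covariance matrix, with a volume attached to a unitary
evolution. A scalar inequality is applied at the eigenvalues, and the resulting
comparison of quadratic forms is converted into a comparison of Gram
determinants. Similar steps appear below. The first one, with a different scalar
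inequality, bounds the volume of a cooled vector by volumes along the unitary
evolution. The second one, in a version with traces, is repeated from site to
site to bound the latter.

\section{Relation to the spectral gap}

We consider Hamiltonians $H=\sum_{x=1}^{n-1}h_x$, where $h_x$ is self-adjoint
and acts on the sites $x$ and $x+1$. Fix $J\ge1$ such that
\begin{equation}\label{E:J}
h_x=\sum_aJ_{x,a}\,X_{x,a}\otimes Y_{x,a},\qquad J_{x,a}\ge0,\quad
\sum_aJ_{x,a}\le J,
\end{equation}
with contractions $X_{x,a}$ and $Y_{x,a}$. The chain is called {\bf normalized}
if $\|h_x\|\le1$ for all $x$. In that case we take $J=d^2$, which is possible
by expansion in an orthogonal basis of product unitaries. Interactions of
finite range are brought to this form by grouping sites.

For $0<\Delta\le1$ we say that the chain has {\bf gap} $\Delta$ if the smallest
eigenvalue $E_0$ of $H$ is simple and all other eigenvalues are at least
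$E_0+\Delta$. The normalized ground state is denoted by $\psi$. For an accuracy
$0<\eps\le1/2$ we write
$$
L:=\log(n/\eps).
$$

Consider normalized chains with $d$ fixed. Arad, Kitaev, Landau and Vazirani
\cite{AKLV} and Huang \cite{Hu1} showed that $\psi$ is approximated within
$\eps$ by a vector of bond dimension $\chi$, and bounded its entropies, with
\begin{equation}\label{E:old}
\log\chi=\tilde O\big(\Delta^{-1}+\Delta^{-1/4}L^{3/4}\big),\qquad
S_\alpha=\tilde O\big(\alpha^{-3}\Delta^{-1}\big).
\end{equation}
Here $\tilde O$ hides logarithmic factors. The proofs apply a Chebyshev
polynomial to a Hamiltonian whose high energies have been truncated. (For
frustration-free chains the truncation is less costly, and the same method
leads to the power $L^{2/3}$ up to logarithms.) We prove for all gapped chains
that
\begin{equation}\label{E:new}
\log\chi=O\big(\Delta^{-1}+\Delta^{-1/3}L^{2/3}\big),\qquad
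S_\alpha=O\big(\alpha^{-2}\Delta^{-1}\big).
\end{equation}
The idea of gaining from many neighbouring cuts at once is taken from
\cite{AKLV}. For $\alpha=1$ we only recover the known order $1/\Delta$, and for
general normalized chains the dependence on $d$ is better in \cite{AKLV}.

In the opposite direction, chains with $S_1$ nearly of order $\Delta^{-1/4}$
were constructed in \cite{GH}, and the order $\Delta^{-1/2}$ was reached in
\cite{ABHHT}. Kuwahara recently found chains whose low temperature states have
R\'enyi entanglement at least of order $\alpha^{-2}$
\cite[Corollary H.3]{Ku}, so we claim no priority for this lower exponent at a
fixed gap. The example of Section 5 matches (\ref{E:new}) in the gap and in the
other parameter simultaneously.

The first polynomial time algorithm for $\psi$ is due to Landau, Vazirani and
Vidick \cite{LVV}. There, and for general chains in \cite{ALVV}, the degree of
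the polynomial grows with $1/\Delta$. Huang \cite{Hu2} obtained a fixed degree
up to constant and subpolynomial factors depending on the gap. As far as we
know, the bound $2^{O(1/\Delta)}(n/\eps)^{O(1)}$ of Section 6 is the first one
for general chains that stays polynomial when the gap is of order $1/\log n$.

\section{Inequalities}

We begin with the scalar inequality. It is an instance of Carleman's method of
recovering an analytic function from a part of its boundary values.

\begin{lemma}\label{L:scalar}
Let $\beta,T>0$, $0<\eta\le1$ and $\theta=\frac2\pi\arctan(T/\beta)$. There is
a function $g$ on $[-T,T]$ with $\int|g(t)|\,dt=\theta\eta^{\theta-1}$ such that
$$
\Big|e^{-\beta x}-\int_{-T}^Tg(t)e^{-\im tx}\,dt\Big|\le(1-\theta)\eta^\theta
\qquad\mbox{for all }x\ge0 .
$$
\end{lemma}

\proof
Let $u(z)$ be the harmonic measure of the segment $[-\im T,\im T]$ in the
half-plane $\mathrm{Re}\,z>0$. Then $u(\beta)=\theta$. Let $\tilde u$ be the
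conjugate harmonic function with $\tilde u(\beta)=0$. The function
$G=\eta^{\theta-u-\im\tilde u}$ is bounded and analytic, and $G(\beta)=1$. Its
boundary values $G(\im t)$ have modulus $\eta^{\theta-1}$ for $|t|<T$ and
$\eta^\theta$ for $|t|>T$. If $x\ge0$, then $G(z)e^{-zx}$ is bounded, so the
Poisson formula gives
$$
e^{-\beta x}=\int_{-\infty}^\infty g(t)e^{-\im tx}\,dt,\qquad
g(t):=\frac{\beta\,G(\im t)}{\pi(\beta^2+t^2)} .
$$
The integral of $|g|$ is $\theta\eta^{\theta-1}$ over $|t|<T$ and
$(1-\theta)\eta^\theta$ over $|t|>T$. \qed

\medskip
The inequality holds on the whole half-line. It can therefore be applied to any
number of copies of a system, and this yields a determinant inequality.

\begin{Thm}\label{T:vol}
Assume that $K\ge0$ acts on $\iH_A\otimes\iH_B$ and $\varphi$ is a unit vector.
Then, with $\beta,T,\theta$ as above,
$$
V_r(e^{-\beta K}\varphi)\le\max_{|t|\le T}V_r(e^{-\im tK}\varphi)^\theta .
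$$
\end{Thm}

\proof
Take any $0<\eta\le1$ such that $V_r(e^{-\im tK}\varphi)\le\eta$ for $|t|\le T$.
Let $K_r\ge0$ be the sum of the $r$ copies of $K$ on
$(\iH_A\otimes\iH_B)^{\otimes r}$. Lemma \ref{L:scalar}, applied at the
eigenvalues of $K_r$, gives
\begin{equation}\label{E:tensor}
\Big\|(e^{-\beta K}\varphi)^{\otimes r}
-\int_{-T}^Tg(t)\,(e^{-\im tK}\varphi)^{\otimes r}\,dt\Big\|
\le(1-\theta)\eta^\theta .
\end{equation}
Given orthonormal systems $(a_i)$ and $(b_j)$, let $a$ and $b$ be their
normalized antisymmetric tensor products. For every $\phi$ we have
$$
\<a\otimes b,\phi^{\otimes r}\>=\Det\big[\<a_i\otimes b_j,\phi\>\big]_{i,j=1}^r .
$$
Hence (\ref{E:tensor}) and (\ref{E:vol}) imply
$V_r(e^{-\beta K}\varphi)\le\theta\eta^{\theta-1}\eta+(1-\theta)\eta^\theta
=\eta^\theta$. \qed

\medskip
The theorem can also be read as the classical two-constants theorem for the
determinant in (\ref{E:vol}).

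To estimate its right-hand side we need a lemma similar to \cite[Lemma 2]{GHP}. There
one positive form is dominated by another. Here only the trace of one form with
respect to the other is bounded, and this produces a gain for large $r$.

\begin{lemma}\label{L:gram}
If $B$ is a Hilbert-Schmidt operator between two Hilbert spaces, then for all
vectors $f_1,\dots,f_r$
$$
\Det\big[\<Bf_i,Bf_j\>\big]_{i,j=1}^r\le
\Big(\frac{\|B\|_2^2}{r}\Big)^r\,\Det\big[\<f_i,f_j\>\big]_{i,j=1}^r .
$$
\end{lemma}

\proof
Both sides vanish for linearly dependent vectors. Otherwise a change of basis
in their span multiplies the two determinants by the same factor, so the $f_i$
can be taken orthonormal. The matrix on the left is then positive with trace at
most $\|B\|_2^2$, and the arithmetic-geometric mean inequality applies. \qed

\medskip
Fix a cut $x$ and an integer $r\ge2$, and put
$\ell=\lceil\log r/(4\log d)\rceil$. Thus $d^{\ell-1}\le r^{1/4}$. We write the
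space of the chain as
\begin{equation}\label{E:layers}
\iH_0\otimes\iH_1\otimes\dots\otimes\iH_\ell ,
\end{equation}
where $\iH_0$ belongs to the sites $1,\dots,x$, the space $\iH_k$ to the site
$x+k$ for $0<k<\ell$, and $\iH_\ell$ to all remaining sites. If the chain ends
earlier, then the missing factors are $\bbbc$ and the missing interactions are
zero. The next proof reads the time evolution in the direction of space, as is
done numerically in \cite{BHVC}.

\begin{Thm}\label{T:real}
Assume that the unit vector $\varphi$ is a product with respect to
{\rm(\ref{E:layers})}. Then at the cut $x$
$$
V_r(e^{-\im tH}\varphi)^{1/r}\le\exp\Big(-\frac{\log^2r}{16\log d}\Big)
\qquad\mbox{for }|t|\le\frac{\log r}{8J}.
$$
\end{Thm}

\proof
Replacing $H$ by $-H$ if necessary, let $t\ge0$. Write
$H=H'+\sum_{k=1}^\ell h_{x+k-1}$. Every term of $H'$ acts within a single
factor of (\ref{E:layers}), and $h_{x+k-1}$ couples $\iH_{k-1}$ with $\iH_k$.

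For $1\le k\le\ell$ let $\Omega_k$ be the set of finite sequences
$\omega=((t_1,a_1),\dots,(t_p,a_p))$, where $p\ge0$, $0<t_1<\dots<t_p<t$, and
the $a_j$ are indices in the expansion (\ref{E:J}) of $h_{x+k-1}$. It carries
the measure $d\mu_k=\prod_jJ_{x+k-1,a_j}\,dt_j$, whose total mass is at most
$m:=e^{Jt}$.

Expand $e^{-\im tH}$ in the Dyson series around $H'$, insert (\ref{E:J}), and
sort the inserted interactions according to $k$. Every integrand is a tensor
product of contractions. The factor on $\iH_k$ is the free evolution of $\iH_k$,
interrupted by the operators $Y$ listed in $\omega_k$ and the operators
$-\im X$ listed in $\omega_{k+1}$. It does not depend on the other sequences.
Consequently
\begin{equation}\label{E:dyson}
e^{-\im tH}\varphi=\int\zeta_0(\omega_1)\otimes\zeta_1(\omega_1,\omega_2)
\otimes\dots\otimes\zeta_\ell(\omega_\ell)\ d\mu_1\cdots d\mu_\ell
\end{equation}
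with vectors $\zeta_k\in\iH_k$ of norm at most one.

Let $\Omega_{\ell+1}$ be a single point of mass one, and let $\iK_k$ be the
space of square integrable functions on $\Omega_k$ with values in
$\iH_1\otimes\dots\otimes\iH_{k-1}$ (scalar functions for $k=1$). For
$1\le k\le\ell$ define $B_k:\iK_k\to\iK_{k+1}$ by
$$
(B_kf)(\omega')=\int f(\omega)\otimes\zeta_k(\omega,\omega')\,d\mu_k(\omega).
$$
This is an integral operator with kernel of norm at most one, tensored with an
identity of dimension at most $d^{\ell-1}$. Hence
$$
\|B_k\|_2^2\le d^{\ell-1}m^2\quad(k<\ell),\qquad\|B_\ell\|_2^2\le d^{\ell-1}m .
$$

Let $e_1,\dots,e_r\in\iH_0$ be the first $r$ left Schmidt vectors of
$e^{-\im tH}\varphi$, and put $f_i(\omega)=\<e_i,\zeta_0(\omega)\>$. Since
$\sum_i\|f_i\|^2\le m$, the Gram determinant of the $f_i$ is at most $(m/r)^r$.
By (\ref{E:dyson}) the vectors $B_\ell\cdots B_1f_i$ are the right Schmidt
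vectors multiplied by the Schmidt coefficients, so their Gram determinant is
$V_r(e^{-\im tH}\varphi)^2$. Using Lemma \ref{L:gram} $\ell$ times we get
$$
V_r(e^{-\im tH}\varphi)^{2/r}\le\Big(\frac{d^{\ell-1}m^2}{r}\Big)^\ell
\le r^{-\ell/2},
$$
because $d^{\ell-1}\le r^{1/4}$ and $m^2\le r^{1/4}$. It remains to recall that
$\ell\ge\log r/(4\log d)$. \qed

\medskip
The gap has played no role so far. It enters when the two determinant
inequalities are combined.

\begin{Thm}\label{T:main}
Assume that the chain has gap $\Delta$, and let
$$
\xi:=\frac{1024\,J\log d}{\Delta}.
$$
Then at every cut the eigenvalues of the reduced density matrix of the ground
state satisfy
\begin{equation}\label{E:main}
\lambda_r\le\exp\big(-\xi^{-1/2}\log^{3/2}r\big)\qquad(r\ge1).
\end{equation}
\end{Thm}

\proof
Put $y=\xi^{-1/2}\log^{3/2}r$. If $y\le\log r$, then (\ref{E:main}) follows
from $\lambda_r\le1/r$. So let $y>\log r$, that is $\log r>\xi$.

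Let $a\otimes b$ be the first pair of Schmidt vectors of $\psi$. Expand
$b=\sum_\sigma\sigma\otimes b_\sigma$, where $\sigma$ runs over a product basis
of $\iH_1\otimes\dots\otimes\iH_{\ell-1}$. There are at most $r^{1/4}$ terms,
so $\|b_\sigma\|\ge r^{-1/8}$ for some $\sigma$. The unit vector
$\varphi=a\otimes\sigma\otimes b_\sigma/\|b_\sigma\|$ is a product with respect
to (\ref{E:layers}), and
$$
\mu:=\<\psi,\varphi\>=s_1(\psi)\|b_\sigma\|\ge r^{-1/8}s_1(\psi).
$$

Apply Theorem \ref{T:vol} with
$$
K=H-E_0,\qquad T=\frac{\log r}{8J},\qquad\beta=\frac{2y}{\Delta}.
$$
Since $\beta\ge T$, we have $\theta\ge T/(2\beta)$. The shift by $E_0$ changes
the unitary evolution only by a phase, so Theorem \ref{T:real} gives
$$
s_r(e^{-\beta K}\varphi)\le V_r(e^{-\beta K}\varphi)^{1/r}
\le\exp\Big(-\frac{\log^3r}{256\,\beta J\log d}\Big)=e^{-2y}.
$$
On the other hand, the gap implies
$\|e^{-\beta K}\varphi-\mu\psi\|\le e^{-\beta\Delta}=e^{-2y}$. By (\ref{E:sv})
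we obtain $\mu\,s_r(\psi)\le2e^{-2y}$. Finally,
$$
\lambda_r\le s_1(\psi)s_r(\psi)\le2r^{1/8}e^{-2y}\le e^{-y},
$$
since $2r^{1/8}\le r\le e^y$. \qed

\medskip
The bounds (\ref{E:new}) now follow by summation.

\begin{Thm}\label{T:cor}
Under the same assumption, at every cut
$$
S_\alpha\le\frac{40\,\xi}{\alpha^2}\qquad(0<\alpha\le1).
$$
Moreover, $\|\psi-\iR_\chi\psi\|\le\eps$ whenever
$\log\chi\ge16\xi+(16\xi L^2)^{1/3}$.
\end{Thm}

\proof
By (\ref{E:main}) we have $\lambda_r^\alpha\le r^{-2}$ for
$\log r\ge4\xi/\alpha^2$. Therefore
$\sum_r\lambda_r^\alpha\le e^{4\xi/\alpha^2}+1\le e^{5\xi/\alpha^2}$, and
$S_\alpha\le10\xi/\alpha^2$ for $\alpha\le1/2$. For larger $\alpha$ use
$S_\alpha\le S_{1/2}\le40\xi$.

If $r>\chi$, then $\xi^{-1/2}\log^{3/2}r$ is at least $4\log r$ and at least
$4L$. Hence $\lambda_r\le r^{-2}e^{-2L}$, and (\ref{E:round}) gives
$\|\psi-\iR_\chi\psi\|^2\le ne^{-2L}\le\eps^2$. \qed

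\medskip
The chain was not assumed to be normalized in this section. For example, a
two-dimensional strip of width $w$ is a chain for which both $J$ and $\log d$
are $O(w)$. Across the strip we get $S_\alpha=O(w^2\alpha^{-2}\Delta^{-1})$.

\section{Optimality}

In the following example, halves of entangled pairs are carried across the cut
by an exclusion process. The transport of qubits by means of holes is borrowed
from \cite{GH}. The exponent $3/2$ reflects the fact that a current of $q$
particles in time $\tau$ has probability of the form $\exp(-cq^3/\tau)$, as
found by Derrida and Gerschenfeld \cite{DG}. We prove the finite version that is
needed, using the transformation of G\"artner \cite{Ga}.

\begin{lemma}\label{L:ssep}
Let $q$ particles start at the sites $1,\dots,q$ of $\{1,\dots,2q\}$, and let
each of them jump to each empty neighbouring site at rate one. Assume that
$\gamma q\ge3$. Then the probability that at time $q/\gamma$ at least $q/4$
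particles are in the right half is at least $\frac12\exp(-\gamma q^2-q)$.
\end{lemma}

\proof
Consider first the process with rates $e^\gamma$ to the right and $e^{-\gamma}$
to the left. Let $N_x$ be the number of particles at sites greater than $x$,
and put $Z_x=\exp(-2\gamma N_x-\gamma x)$. Then $Z_0=Z_{2q}=e^{-2\gamma q}$ at
all times, and initially $Z_x\le e^{-\gamma q}$ for all $x$.

For $0<x<2q$ the generator sends $Z_x$ to $-2Z_x\sinh\gamma$, to
$2Z_x\sinh\gamma$ or to $0$, according as the occupation numbers of the sites
$x,x+1$ are $(1,0)$, $(0,1)$ or equal. In each case the result is
$Z_{x-1}+Z_{x+1}-2Z_x\cosh\gamma$. Thus the expectations $u_x$ of $Z_x$ solve
$$
\dot u_x=u_{x-1}+u_{x+1}-2u_x\cosh\gamma .
$$
Since $2\cosh\gamma-2\ge\gamma^2$, the maximum principle gives
$u_x(t)\le e^{-2\gamma q}+e^{-\gamma q-\gamma^2t}$. At time $q/\gamma$ the
expectation of $e^{-2\gamma N_q}$ is therefore at most $2e^{-\gamma q}$. By
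Markov's inequality the event $N_q<q/4$ has probability at most
$2e^{-\gamma q/2}<1/2$.

On paths up to time $q/\gamma$, the density of the symmetric process with
respect to the biased one is
$$
\exp\Big(-\gamma R+\int_0^{q/\gamma}
\big((e^\gamma-1)n_++(e^{-\gamma}-1)n_-\big)\,dt\Big).
$$
Here $R\le q^2$ is the total displacement of the particles, and $n_+$, $n_-$
are the numbers of possible jumps to the right and to the left. As
$|n_+-n_-|\le1$, the integrand is at least $-\gamma$. So the density is at
least $\exp(-\gamma q^2-q)$. \qed

\begin{Thm}\label{T:ex}
There are absolute constants $\Delta_0,C>0$ with the following property. If
$\Delta\le\Delta_0$ and $\log r\ge1/\Delta$, then some normalized chain with
$d=49$, at most $C\log r$ sites and gap $\Delta$ has a cut at which
$$
\lambda_r\ge\exp\big(-C\sqrt\Delta\,\log^{3/2}r\big).
$$
\end{Thm}

\proof
Let $0<\delta\le1$, and let $q$ be an even integer with $\delta q\ge9$. We take
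$2q$ sites, each with the seven-dimensional space
$$
\bbbc|\bot\>\oplus\Big(\bbbc^2\otimes\big(\bbbc|\circ\>\oplus\bbbc^2\big)\Big).
$$
A site in the state $|\bot\>$ is called inactive. An active site holds a fixed
qubit together with either a hole $|\circ\>$ or a mobile qubit. Let $Q_x$ be the
projection onto the active states of the site $x$. For $x\le q$ let $|w_x\>$ be
the state $(|00\>+|11\>)/\sqrt2$ of a fixed and a mobile qubit, and for $x>q$
let $|w_x\>=|0\>\otimes|\circ\>$. Put
$$
W_x=Q_{x-1}\,|w_x\>\<\bot|_x\,(I-Q_{x+1}),
$$
where factors referring to nonexistent sites are omitted. Let $M_x$ move a
mobile qubit from $x$ into a hole at $x+1$, leaving a hole at $x$, and let it
vanish when this is not possible. These operators are partial isometries with
square zero. For such an operator $W$, the operator
$\Gamma(W):=W^*W+WW^*-W-W^*$ lies between $0$ and $2I$. Define
\begin{align*}
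H_0&=\delta Q_1+\sum_{x=1}^{2q-1}\big((I-Q_x)Q_{x+1}+\Gamma(M_x)\big)
+\sum_{x=2}^{2q-1}\Gamma(W_x)+\delta\,\Gamma(W_{2q}),\\
H&=H_0-\frac\delta4(W_1+W_1^*).
\end{align*}

We first check the gap. Let $\Phi$ be the state with all sites inactive, so
$H_0\Phi=0$. In any other pattern of activity either the first site is active
or an inactive site is followed by an active one. Hence
$H_0\ge\delta(I-|\Phi\>\<\Phi|)$. Since $\|W_1+W_1^*\|=1$ and
$\<\Phi,H\Phi\>=0$, we have $-\delta/4\le E_0\le0$, while the second eigenvalue
of $H$ is at least $3\delta/4$. So $H$ has gap $3\delta/4$. Choose the phase of
$\psi$ so that $z:=\<\Phi,\psi\>\ge0$. From
$0\ge E_0\ge\delta(1-z^2)-\delta/4$ we get $z\ge1/2$.

Next we describe $\psi$. A configuration is a pair $\sigma=(j,A)$ with
$1\le j\le2q$, $A\subset\{1,\dots,j\}$ and $|A|=\min\{j,q\}$. In the
corresponding unit vector $|\sigma\>$ the active sites are $1,\dots,j$ and the
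mobile qubits occupy $A$. The $i$th mobile qubit from the left is in the state
$(|00\>+|11\>)/\sqrt2$ with the fixed qubit of the site $i$, and the other fixed
qubits are in the state $|0\>$. These vectors are orthonormal and their span is
invariant under $H_0$. On this span $H_0=\delta+\iL$, where $-\iL$ generates the
following symmetric Markov process $\sigma_t$. The particles perform the
exclusion process in the active region, and the moves $W_x,W_x^*$ with $x\ge2$
are made at rate one, except that the rate is $\delta$ for $x=2q$.

Together with $\Phi$ the vectors $|\sigma\>$ span a subspace invariant under
$H$. It contains a vector of mean energy zero, and hence it contains $\psi$. In
this subspace $W_1+W_1^*$ only connects $\Phi$ with the configuration
$\sigma_0=(1,\{1\})$. The eigenvalue equation therefore gives
\begin{equation}\label{E:amp}
\<\sigma|\psi\>=\frac{z\delta}4\,\<\sigma|(\iL+\delta-E_0)^{-1}|\sigma_0\>
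\ge\frac\delta8\int_0^\infty e^{-2\delta t}\,
\mathrm{Prob}(\sigma_t=\sigma)\,dt ,
\end{equation}
where the process starts at $\sigma_0$.

Put $\gamma=\sqrt{\delta/q}$, $\tau=q/\gamma$ and $y=\sqrt\delta\,q^{3/2}$. Then
$$
\gamma q\ge3,\qquad\gamma q^2=\delta\tau=y,\qquad\log(1/\delta)\le q\le y .
$$
Let $0\le s\le1$. Consider the paths that activate one new site in each of the
first $2q-1$ unit time intervals and make no other jump until time $2q-1+s$.
Along them the total jump rate is at most $3$, so they have probability at least
$\delta e^{-6q}$. They end at $(2q,\{1,\dots,q\})$. From there the process is
the one of Lemma \ref{L:ssep}, until the last site is deactivated, which happens
at rate at most $\delta$. Thus, with probability at least
$$
\delta e^{-6q}\cdot e^{-\delta\tau}\cdot\tfrac12e^{-\gamma q^2-q},
$$
at time $2q-1+s+\tau$ all sites are active and at least $q/4$ particles are in
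the right half. There are at most $4^q$ such configurations. Integrating over
$s$ in (\ref{E:amp}), we find one of them, say $\sigma$, with
$\<\sigma|\psi\>\ge e^{-C'y}$, where $C'$ is an absolute constant.

Let $N\ge q/4$ be the number of particles of $\sigma$ in the right half. At the
middle cut $|\sigma\>$ has $2^N$ Schmidt coefficients equal to $2^{-N/2}$. The
projection onto the pattern of holes and particles of $\sigma$ is a product
across the cut, and it sends $\psi$ to $\<\sigma|\psi\>|\sigma\>$. By
(\ref{E:sv}),
\begin{equation}\label{E:exlow}
s_r(\psi)\ge2^{-q/2}e^{-C'y}\qquad\mbox{for }r\le2^{q/4}.
\end{equation}

Finally, group the sites in pairs and divide $H$ by a suitable absolute
constant. This gives a normalized chain of $q$ sites with $d=49$ and gap
$\Delta_0\delta$, where $\Delta_0\le1$ is absolute. The middle cut survives
because $q$ is even. Take $\delta=\Delta/\Delta_0$, and let $q$ be the least
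even integer with $q\ge9\log r$. Then $\delta q\ge9$ and $r\le2^{q/4}$, so
(\ref{E:exlow}) gives the statement. \qed

\medskip
It follows that both bounds in (\ref{E:new}) have the right order, the first
for large $L$ and the second for small $\alpha$. A restriction in terms of $n$
is needed in the first, since always $\log\chi\le n\log d$.

\begin{Thm}\label{T:low}
There are absolute constants $\alpha_0,c,C_1>0$ such that the following holds
for $\Delta\le\Delta_0$, within the class of normalized chains with $d=49$ and
gap $\Delta$. For every $\alpha\le\alpha_0$ some chain has a cut with
$$
S_\alpha\ge\frac{c}{\alpha^2\Delta}.
$$
If $L\ge C_1/\Delta$ and $\Delta^{-1/3}L^{2/3}\le n$, then for some chain of $n$
sites every vector within distance $\eps$ of the ground state has bond dimension
at least $\exp(c\,\Delta^{-1/3}L^{2/3})$.
\end{Thm}

\proof
Let $C$ be the constant of Theorem \ref{T:ex}, and let $r$ be the integer part
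of $\exp(1/(4C^2\alpha^2\Delta))$. For small $\alpha_0$ that theorem applies,
and $S_\alpha\ge\log(r\lambda_r^\alpha)\ge\frac12\log r$.

For the second statement let $r$ be the integer part of
$\exp(c'\Delta^{-1/3}L^{2/3})$. Note that $\Delta^{-1/3}L^{2/3}\le\min\{n,L\}$.
Choose first $c'$ small and then $C_1$ large. Then Theorem \ref{T:ex} gives a
chain of $m\le\min\{n,L\}$ sites whose ground state $\psi$ has
$\lambda_r\ge e^{-L/2}$. Place $k=\lfloor n/m\rfloor\ge n/(2L)$ uncoupled copies
in a row. Put each remaining site into a fixed state by a one-site term; these
sites do not affect the argument.

We claim that every $\phi$ of bond dimension less than $r$ satisfies
$$
|\<\psi^{\otimes k},\phi\>|^2\le(1-\lambda_r)^k\|\phi\|^2 .
$$
Indeed, $\phi=P\phi$ for a projection $P$ of rank less than $r$ on the left part
of the first copy, and $\|P\psi\|^2\le1-\lambda_r$. Hence
$\<\psi^{\otimes k},\phi\>=\<\psi^{\otimes(k-1)},\phi'\>$, where $\phi'$ is the
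partial inner product of $\phi$ with $P\psi$. The vector $\phi'$ again has bond
dimension less than $r$, and $\|\phi'\|^2\le(1-\lambda_r)\|\phi\|^2$. The claim
follows by induction.

For large $C_1$ we have $k\lambda_r\ge\eps e^{L/2}/(2L)\ge\eps$. So
$(1-\lambda_r)^k\le e^{-\eps}<1-\eps^2$, and the distance of $\phi$ from the
ground state exceeds $\eps$. \qed

\section{Computation of the ground state}

In this section the chain is normalized, and constants may depend on $d$ unless
they are called absolute. We count operations in exact arithmetic. Elementary
functions and Gaussian random numbers have unit cost, and a singular value
decomposition has polynomial cost.

The first step is to compute the unitary evolution with very high precision.
A bond dimension $\exp\tilde O(T+\sqrt{T\log(n/\eps)})$ for times up to $T$ and
error $\eps$ is known from \cite{KAA}. Theorem \ref{T:real} allows an error of
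order $e^{-T^2}$ at bond dimension $e^{O(T)}$.

\begin{lemma}\label{L:prop}
There are constants $T_0$ and $C$ with the following property. Let $T\ge T_0$
be an integer with $n\le e^{T^2}$, and let $|t|\le T$. With $ne^{CT}$ operations
one can compute a matrix product operator $U$ of bond dimension at most $e^{CT}$
such that $\|U-e^{-\im tH}\|\le ne^{-T^2}$.
\end{lemma}

\proof
We reduce the problem to short intervals as in \cite{Osb}. Put $w=4T^2$, and let
$H'$ be $H$ without the terms $h_b$ for which $w$ divides $b$. Let $H'_b$ be the
sum of the terms of $H'$ supported in the interval $(b-w/2,b+w/2]$. The
Lieb-Robinson bound \cite{LR}, see also \cite{Osb}, gives
$$
\big\|e^{\im sH'}h_be^{-\im sH'}-e^{\im sH'_b}h_be^{-\im sH'_b}\big\|
\le C_0\,e^{C_0|s|-w/2}
$$
with an absolute constant $C_0$. The unitaries $e^{\im sH'}e^{-\im sH}$ are
generated by the Hamiltonian $\sum_be^{\im sH'}h_be^{-\im sH'}$. Since the
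intervals are disjoint, Duhamel's formula yields
\begin{equation}\label{E:three}
\Big\|e^{-\im tH}-e^{-\im tH'}\prod_be^{\im tH'_b}e^{-\im t(H'_b+h_b)}\Big\|
\le nTC_0\,e^{C_0T-2T^2}\le\tfrac12ne^{-T^2}
\end{equation}
for large $T_0$. The second operator consists of three layers, each a tensor
product of evolutions on at most $w$ sites.

Consider one such evolution $G(s)=e^{-\im sK}$ on $m\le w$ sites. The unit
vector $d^{-m/2}G(s)\in M_d^{\otimes m}$ arises from the product vector
$d^{-m/2}I$ under the Hamiltonian of left multiplication by $K$. This is a chain
with local dimension $d^2$ and the same $J$. By Theorem \ref{T:real}, at every
cut
$$
s_r(G(s))\le d^{w/2}\exp\Big(-\frac{\log^2r}{32\log d}\Big)
\qquad(|s|\le T,\ \log r\ge8JT).
$$
Let $\nu$ be a large integer constant, fixed below. By (\ref{E:round}) there is
$\chi=e^{O(T)}$ such that every $G(s)$ with $|s|\le T$ is within Hilbert-Schmidt
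distance $\eta:=e^{-\nu T^2}$ of an operator of bond dimension at most $\chi$.

To compute $G(s)$, put $p=\nu T$. Let $X_0$ be the Taylor polynomial of degree
$T$ of $G(2^{-p}s)$, and let $X_{j+1}=\iR_\chi(X_j^2)$. As $K$ has bond
dimension at most $d^2+2$, all of this costs $e^{O(T)}$ operations. Denote
$\|X_j-G(2^{j-p}s)\|_2$ by $\eta_j$. From $\|K\|\le w$ we get
$$
\eta_0\le d^{w/2}(wT2^{-p})^T\le e^{C'T^2}2^{-\nu T^2},
$$
where $C'$ does not depend on $\nu$. If $\eta_j\le1$, then $X_j^2$ is within
$3\eta_j$ of $G(2^{j+1-p}s)$, and (\ref{E:round}) gives
$\eta_{j+1}\le3\eta_j+2T(3\eta_j+\eta)$. Therefore
$$
\eta_{j+1}+\eta\le9T(\eta_j+\eta)\le e^{T/4}(\eta_j+\eta).
$$
For large $\nu$ it follows by induction that
$\eta_j\le e^{\nu T^2/4}(\eta_0+\eta)\le e^{-2T^2}$ for all $j\le p$.

Replace each of the at most $3n$ short evolutions in (\ref{E:three}) by its
approximation $X_p$. The additional error is at most
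$(1+e^{-2T^2})^{3n}-1\le\frac12ne^{-T^2}$, and the bond dimension is at most
$\chi^3$. \qed

\medskip
At this precision the evolutions can be combined with coefficients as large as
$e^{T^2/4}$. We use the Dolph-Chebyshev window \cite{Do} with a wide main lobe,
and place the ground state energy near the edge of the lobe.

\begin{lemma}\label{L:filter}
There is a constant $C_2$ with the following property. Let $T$ be an integer
with $T^2\ge C_2\log n$, and let $|E|\le n$. With $(ne^{C_2T})^{O(1)}$
operations one can compute a matrix product operator $K$ of bond dimension at
most $ne^{C_2T}$. If the chain has gap $\Delta$ and
$E_0+\Delta/2\le E\le E_0+\Delta$, then for some number $Z>0$
$$
\big\|Z^{-1}K-|\psi\>\<\psi|\big\|\le4\exp\big(-\sqrt\Delta\,T^{3/2}/12\big).
$$
\end{lemma}

\proof
Put $a=T/8\ge1$, $N=2n+T$ and $k=NT$. With the Chebyshev polynomial
${\cal T}_k$ define
$$
F(x)={\cal T}_k\Big(\frac{\cos((x-E+a)/N)}{\cos(a/N)}\Big)
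=\sum_{|j|\le k}c_je^{-\im jx/N}.
$$
The coefficients are found from the recursion for ${\cal T}_k$. For $0\le v\le1$
we have ${\cal T}_k(\sec v)\le(\sec v+\tan v)^k\le e^{2kv}$. Hence
$|F|\le e^{T^2/4}$ on the real line, and $|c_j|\le e^{T^2/4}$. Let $K$ be
obtained from $F(H)$ by replacing every $e^{-\im jH/N}$ with the operator of
Lemma \ref{L:prop}. For large $C_2$ the bond dimension and the cost are as
stated, and
$$
\|K-F(H)\|\le(2k+1)\,ne^{-3T^2/4}\le1 .
$$

Assume now the condition on $E$. An eigenvalue $x\ne E_0$ of $H$ satisfies
$a\le x-E+a\le N$, so $|F(x)|\le1$. For $x=E_0$ we have
$0\le x-E+a\le a-\Delta/2$. The argument of ${\cal T}_k$ then exceeds $1$ by at
least
$$
\cos\frac{a-\Delta/2}{N}-\cos\frac aN\ge\frac{\Delta}{2N}\sin\frac a{2N}
\ge\frac{a\Delta}{8N^2}=:u .
$$
It follows that
$$
Z:=F(E_0)\ge\tfrac12(1+\sqrt{2u})^k\ge\tfrac12e^{k\sqrt{2u}/2}
\ge\tfrac12\exp\big(\sqrt\Delta\,T^{3/2}/12\big).
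$$
Since $\|K-Z|\psi\>\<\psi|\,\|\le2$, the statement follows. \qed

\medskip
It remains to find a vector to which $K$ can usefully be applied. This is done
by a sweep along the chain, following the scheme of extension, error reduction
and trimming of \cite{LVV}, with the random sampling of \cite{ALVV}.

\begin{Thm}\label{T:alg}
There is a randomized algorithm which, given $\Delta$, $\eps$ and a normalized
chain with gap $\Delta$, returns with probability at least $2/3$ a matrix
product state within distance $\eps$ of the ground state, up to a phase. The
number of operations is at most
$$
n^c\exp\big(C(\Delta^{-1}+\Delta^{-1/3}L^{2/3})\big),
$$
where $c$ is absolute and $C$ depends only on $d$.
\end{Thm}

\proof
With a large constant $C_3$ put
$$
T=\lceil C_3(\Delta^{-1}+\Delta^{-1/3}L^{2/3})\rceil,\qquad
\eta=4\exp(-\sqrt\Delta\,T^{3/2}/12),
$$
$$
\kappa=ne^{C_2T},\qquad\mu=\frac1{4\sqrt n\,\kappa d},\qquad
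\chi=\lceil(ne^{80\xi}/\mu)^2\rceil .
$$
The number $\sqrt\Delta\,T^{3/2}$ is at least $\sqrt{C_3}\,T$ and at least
$C_3^{3/2}L$. So we can fix $C_3$ in such a way that $T^2\ge C_2\log n$ and
\begin{equation}\label{E:eta}
\eta/\mu\le\eps\sqrt{\Delta/(4n)}\le1/2 .
\end{equation}

The procedure below is run for every multiple $E$ of $\Delta/2$ in $[-n,n]$,
with the operator $K$ of Lemma \ref{L:filter}. A run that meets a zero subspace
or a zero vector is abandoned. We analyse a run with
$E_0+\Delta/2\le E\le E_0+\Delta$.

Let $D_x$ be the reduced density matrix of $\psi$ on the first $x$ sites. For a
vector $v$ on these sites put
$$
p(v):=\<v,D_xv\>^{1/2}=\max_{\|y\|=1}|\<\psi,v\otimes y\>| .
$$
We construct vectors $v_x$ on the first $x$ sites, of norm at most one and bond
dimension at most $\chi$, such that $p(v_x)\ge\mu$. We start from the scalar
$v_0=1$.

Suppose that $v_x$ is given and $x<n$. The matrix product form of $K$ provides
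a decomposition $K=\sum_bK_b\otimes K'_b$ at the cut $x$ with at most $\kappa$
terms. The algorithm forms the space
$$
\iV=\mathrm{span}\{K_bv_x\}\otimes\bbbc^d ,
$$
draws a uniformly distributed unit vector $u\in\iV$, and sets
$v_{x+1}=\iR_\chi u$.

Choose a unit vector $y$ with $\<\psi,v_x\otimes y\>=p(v_x)$. The vector
$K(v_x\otimes y)/(Zp(v_x))$ is within $\eta/\mu\le1/2$ of $\psi$, and it lies in
the tensor product of $\iV$ with the remaining sites. Hence the compression of
$D_{x+1}$ to $\iV$ has trace at least $3/4$. As $\dim\iV\le\kappa d$, it has a
unit eigenvector $e$ with eigenvalue at least $3/(4\kappa d)$. The probability
of $|\<e,u\>|^2<s$ is $1-(1-s)^{\dim\iV-1}\le s\kappa d$. Taking
$s=1/(3n\kappa d)$, we see that $p(u)\ge2\mu$ with probability at least
$1-1/(3n)$.

In that case let $y'$ be a unit vector with $|\<\psi,u\otimes y'\>|\ge2\mu$.
Each truncation in $\iR_\chi$ acts on a vector of norm at most one. So it
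removes a vector whose largest Schmidt coefficient at the cut in question is at
most $\chi^{-1/2}$, and tensoring with $y'$ does not change this. By Theorem
\ref{T:cor}, at every cut $\sum_rs_r(\psi)=e^{S_{1/2}/2}\le e^{80\xi}$. Now
(\ref{E:dual}) gives
$$
p(v_{x+1})\ge2\mu-n\chi^{-1/2}e^{80\xi}\ge\mu .
$$

With probability at least $2/3$ all $n$ steps succeed, and then
$|\<\psi,v_n\>|\ge\mu$. The output of the run is $Kv_n/\|Kv_n\|$. The line
spanned by it is within $\eta/\mu$ of $\psi$, so its energy is at most
$E_0+2n(\eta/\mu)^2$. The algorithm returns the output $\phi$ of least energy
among all runs. By the gap and (\ref{E:eta}),
$$
\min_{|z|=1}\|\phi-z\psi\|^2\le2\big(1-|\<\psi,\phi\>|^2\big)
\le\frac{4n\eta^2}{\Delta\mu^2}\le\eps^2 .
$$

An orthonormal basis of $\iV$ is obtained from the Gram matrix of the spanning
vectors, and $u$ has bond dimension at most $\kappa^2d\chi$. The total cost is
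thus a polynomial of absolute degree in $n,d,\kappa,\chi$ and $1/\Delta$. Since
$\xi=O(T)$, it is at most $n^ce^{O(T)}$. \qed

\medskip
By Young's inequality $C\Delta^{-1/3}L^{2/3}\le L+C^3/\Delta$. The number of
operations is therefore $2^{O(1/\Delta)}(n/\eps)^{O(1)}$, which is polynomial as
long as $\Delta$ is at least of order $1/\log n$. In the range of Theorem
\ref{T:low}, the term $\Delta^{-1/3}L^{2/3}$ is already required by the bond
dimension of the output.

\begin{thebibliography}{99}

\bibitem{ABHHT}
A. Anshu, S. Balasubramanian, J. Haferkamp, A. W. Harrow and X. Tan, Depth-1
expanders on the unitary group and applications, arXiv:2609.01605.

\bibitem{AKLV}
I. Arad, A. Kitaev, Z. Landau and U. Vazirani, An area law and sub-exponential
algorithm for 1D systems, arXiv:1301.1162.

\bibitem{ALVV}
I. Arad, Z. Landau, U. Vazirani and T. Vidick, Rigorous RG algorithms and area
laws for low energy eigenstates in 1D, Comm. Math. Phys. {\bf 356} (2017),
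65--105.

\bibitem{BHVC}
M. C. Ba\~nuls, M. B. Hastings, F. Verstraete and J. I. Cirac, Matrix product
states for dynamical simulation of infinite chains, Phys. Rev. Lett. {\bf 102}
(2009), 240603.

\bibitem{DG}
B. Derrida and A. Gerschenfeld, Current fluctuations of the one dimensional
symmetric simple exclusion process with step initial condition, J. Stat. Phys.
{\bf 136} (2009), 1--15.

\bibitem{Do}
C. L. Dolph, A current distribution for broadside arrays which optimizes the
relationship between beam width and side-lobe level, Proc. IRE {\bf 34} (1946),
335--348.

\bibitem{Ga}
J. G\"artner, Convergence towards Burgers' equation and propagation of chaos for
weakly asymmetric exclusion processes, Stochastic Process. Appl. {\bf 27}
(1988), 233--260.

\bibitem{GHP}
P. Gibilisco, F. Hiai and D. Petz, Quantum covariance, quantum Fisher
information and the uncertainty principle, arXiv preprint, December 2007.

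\bibitem{GH}
D. Gottesman and M. B. Hastings, Entanglement vs.\ gap for one-dimensional spin
systems, New J. Phys. {\bf 12} (2010), 025002.

\bibitem{Ha}
M. B. Hastings, An area law for one-dimensional quantum systems, J. Stat. Mech.
(2007), P08024.

\bibitem{Hu1}
Y. Huang, Area law in one dimension: degenerate ground states and R\'enyi
entanglement entropy, arXiv:1403.0327.

\bibitem{Hu2}
Y. Huang, A polynomial-time algorithm for the ground state of one-dimensional
gapped Hamiltonians, arXiv:1406.6355.

\bibitem{Ku}
T. Kuwahara, The R\'enyi area law conjecture is false below $\alpha=1$ in high
dimensions, arXiv:2610.15199.

\bibitem{KAA}
T. Kuwahara, \'A. M. Alhambra and A. Anshu, Improved thermal area law and
quasilinear time algorithm for quantum Gibbs states, Phys. Rev. X {\bf 11}
(2021), 011047.

\bibitem{LVV}
Z. Landau, U. Vazirani and T. Vidick, A polynomial time algorithm for the ground
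state of one-dimensional gapped local Hamiltonians, Nature Physics {\bf 11}
(2015), 566--569.

\bibitem{LR}
E. H. Lieb and D. W. Robinson, The finite group velocity of quantum spin
systems, Comm. Math. Phys. {\bf 28} (1972), 251--257.

\bibitem{OHA}
K. Okunishi, Y. Hieida and Y. Akutsu, Universal asymptotic eigenvalue
distribution of density matrices and corner transfer matrices in the
thermodynamic limit, Phys. Rev. E {\bf 59} (1999), R6227.

\bibitem{Osb}
T. J. Osborne, Efficient approximation of the dynamics of one-dimensional
quantum spin systems, Phys. Rev. Lett. {\bf 97} (2006), 157202.

\bibitem{Os}
I. V. Oseledets, Tensor-train decomposition, SIAM J. Sci. Comput. {\bf 33}
(2011), 2295--2317.

\bibitem{VC}
F. Verstraete and J. I. Cirac, Matrix product states represent ground states
faithfully, Phys. Rev. B {\bf 73} (2006), 094423.

\bibitem{White}
S. R. White, Density matrix formulation for quantum renormalization groups,
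Phys. Rev. Lett. {\bf 69} (1992), 2863--2866.

\end{thebibliography}

\end{document}
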